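\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ZZ}{\mathcal{Z}_2}
\newcommand{\Pow}{\mathcal{P}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\bP}{\boldsymbol{\Pi}}
\newcommand{\DS}{D_{\Sigma}}

\begin{document}

\title[A trichotomy for definable sets]{A trichotomy for definable sets in proper metric spaces}
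\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a first-order structure on a proper metric space whose basic relations are constructible and in which distances can be compared. We prove that either all its definable sets are Borel, or it interprets second-order arithmetic and defines sets on every level of the projective hierarchy. The first alternative splits in two. If the structure does not interpret B\"uchi's monadic structure of one successor, then no definable set is dense and codense in another. If it does, then every definable set is a boolean combination of $F_\sigma$ sets. The theorem covers all expansions of the real ordered additive group and of local fields by constructible sets, as well as monadic second-order logic over arbitrary expansions of $(\N,<)$. It answers questions of Friedman, Kurdyka, Miller and Speissegger and of Hieronymi.
\end{abstract}

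\maketitle

\section{Introduction}

Let $(M,d)$ be a \textbf{proper} metric space, that is, one in which closed bounded sets are compact. The \textbf{constructible} subsets of $M^n$ are the members of the boolean algebra generated by the closed sets. By a \textbf{proper structure} we mean a relational first-order structure $\M$ with universe $M$ such that every basic relation is constructible and the relation $d(x,y)\leq d(z,w)$ is definable. Every expansion of $(\R,<,+)$ by constructible sets is proper, and so is every such expansion of a local field with its valuation. We study the following question, which was posed for the real field in \cite{FKMS}.
\begin{center}
\emph{How complicated, in the sense of descriptive set theory,\\ can the sets definable in a proper structure be?}
\end{center}

Three kinds of behavior are classical. The real field defines only constructible sets. The two-sorted structure $\B:=(\N,\Pow(\N),\in,s_{\N})$, where $s_\N$ is the successor function, defines sets that are not $F_\sigma$, but only boolean combinations of $F_\sigma$ sets \cite{Buchi,McN,BL}. Second-order arithmetic $\ZZ:=(\N,\Pow(\N),\in,+,\cdot)$ defines every projective set.

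Both $\B$ and $\ZZ$ occur in expansions of the real field that do not define $\N$. Friedman, Kurdyka, Miller and Speissegger \cite{FKMS} found a \textbf{Cantor set}, that is, a subset of $\R$ homeomorphic to $\{0,1\}^\N$, which generates such an expansion interpreting $\ZZ$. Hieronymi \cite{H} found a Cantor set $K$ for which the expansion is governed by $\B$ and defines only Borel sets. Both papers ask whether a constructible set can generate a non-Borel set while the projective complexity of all definable sets stays bounded, and \cite{H} proposes to look for an example using Rabin's theorem. We show that there is no example, over the real field or over any other proper metric space.

As in \cite{AG}, a structure is \textbf{strongly noiseless} if no definable set is both dense and codense in a non-empty definable set.

\begin{thmA}
Let $\M$ be a proper structure. Then exactly one of the following holds.
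\begin{itemize}
\item[(I)] $\M$ does not interpret $\B$. It is strongly noiseless, and every definable set is Borel.
\item[(II)] $\M$ interprets $\B$ but not $\ZZ$. Every definable set is a boolean combination of $F_\sigma$ sets, and some definable set is not $F_\sigma$.
\item[(III)] $\M$ interprets $\ZZ$. For every $N\geq 1$ it defines a set in $\bS^1_N\setminus\bP^1_N$.
\end{itemize}
\end{thmA}

In particular, a proper structure with a decidable theory defines only Borel sets. Moreover, once $\B$ is present, the B\"uchi--McNaughton bound is the only possible bound: a single definable set that violates it yields all of second-order arithmetic.

Earlier general results either assume much more or concern a different kind of tameness. And\'ujar Guerrero \cite{AG} proved that $\mathrm{NTP}_2$ expansions of $(\R,<,+)$, and of many other uniform structures, by constructible sets define only constructible sets. Such structures do not interpret $\B$. Hieronymi and Walsberg \cite{HW26} recently proved Miller's conjecture: in an expansion of the real field by constructible sets that does not define $\N$, every definable set has interior or is nowhere dense. That theorem applies to the structure from \cite{FKMS}, so it cannot bound descriptive complexity. Theorem A uses no algebraic structure. On the real line it also covers expansions that define dense and codense sets, such as the expansion of $(\R,<,+)$ by the ternary Cantor set. There we can say more.

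\begin{thmB}
Let $\mathcal R$ be an expansion of $(\R,<,+)$ by constructible sets.
\begin{enumerate}
\item $\mathcal R$ interprets $\B$ if and only if it defines a Cantor set.
\item If $\mathcal R$ defines a Cantor set and does not interpret $\ZZ$, then every definable set is a boolean combination of $F_\sigma$ sets.
\item If $\mathcal R$ does not interpret $\ZZ$, then it has definable Skolem functions.
\end{enumerate}
\end{thmB}

The implication from right to left in (1) is due to Hieronymi and Walsberg \cite[Theorem B]{HW18}, who asked about its converse. The structures $(\mathcal R,K)$ of \cite[Theorem B]{H} define only Borel sets, so they do not interpret $\ZZ$. By (2) they define only boolean combinations of $F_\sigma$ sets. This was left open in \cite[Remark 2]{H}.

The bound in case (II) comes from a quantifier elimination. The second part of the next theorem shows that a feature which \cite{H} obtains by a careful choice of $K$ is in fact unavoidable.

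\begin{thmC}
Let $\M$ be a proper structure in case \textup{(II)}. Then there is a definable set of distances $q_0>q_1>\cdots$ converging to $0$, all of whose subsets are uniformly definable, with the following properties.
\begin{enumerate}
\item Every definable set is a boolean combination of sets $\bigcup_n F_n$, where each $F_n$ is closed and $\{(q_n,x): x\in F_n\}$ is definable.
\item If the language is countable, then every relation that $\M$ induces on the resulting copy of $\B$ is already definable in $\B$ with parameters.
\end{enumerate}
\end{thmC}

The proof runs as follows. Suppose first that no definable chain of nowhere dense subsets of a closed definable set has dense union. Then $\M$ is strongly noiseless, and Suslin's theorem shows that projection preserves Borel definable sets (Section \ref{sec:chains}). If there is such a chain, we compare the rates at which it approaches two points, and so obtain a copy of $\B$ on a sequence of distances (Section \ref{sec:scale}). The central step is in Section \ref{sec:memory}: unless $\ZZ$ is interpretable, a formula can pass only a bounded amount of information between distant parts of this sequence, uniformly in its parameters. In Section \ref{sec:qe} this lets us replace the search for a witness of an existential formula by the run of a finite automaton, to which McNaughton's theorem applies.

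\subsection*{Remarks}

\textbf{1.} Let $\mathcal N$ be an expansion of $(\N,<)$ by arbitrary relations. Its monadic second-order logic is the first-order logic of a proper structure on $\Pow(\N)$: use inclusion, transfer the relations of $\mathcal N$ to singletons, and let $d(S,T)=2^{-\min(S\triangle T)}$. So either every monadically definable $\omega$-language is a boolean combination of $F_\sigma$ sets, or $\ZZ$ is interpretable. For undecidability results on extensions of $\B$, see \cite{ER,BKSZ}.

\textbf{2.} Theorem A applies to the valued field $\mathbb F_p((t))$. Thus this field interprets second-order arithmetic if it defines a single non-Borel set. We do not determine which case it belongs to.

\textbf{3.} The comparison of distances cannot be dropped. The monadic structure of two successors lives on a compact metrizable space, has closed basic relations, and is decidable \cite{Rabin}. Yet it defines the non-Borel set of all sets of nodes that contain an infinite chain.

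\textbf{4.} In case (I) our proof gives no bound on the Borel ranks of definable sets, and we do not know whether there is one.

\subsection*{Notations}
Definitions and interpretations may use parameters unless we say otherwise. To interpret a structure means to interpret an isomorphic copy of it, not merely a model of its theory. For $A\subseteq X\times Y$ we write $A_x$ for the section over $x\in X$ and $\pi(A)$ for the projection to $X$. The closure of $A$ is $\cl(A)$, and $d(x,\emptyset)=+\infty$. A \textbf{chain} is a family of sets linearly ordered by inclusion.

We write $\Fin$ for the set of finite subsets of $\N$. For tuples $s\in\Fin^\ell$, unions and intersections are taken coordinatewise, and $s\subseteq I$ means that every coordinate is a subset of $I$. Such a tuple is non-empty if some coordinate is, and then $\max s$ is the largest number occurring in it.

\section{Preliminaries}

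From now on $\M$ is a proper structure. If $M$ is discrete, then $M$ is countable and every subset of $M^n$ is closed, so case (I) holds. We therefore assume that $M$ has a non-isolated point $o$.

\subsection*{Distances}
The set $\Gamma:=d(M\times M)$ is the quotient of $M^2$ by a definable equivalence relation, and its order is definable. We treat it as an additional sort. It contains arbitrarily small positive numbers. Products carry the maximum metric, which again takes values in $\Gamma$. If $F$ is closed and non-empty, then $d(x,F)$ is attained and so belongs to $\Gamma$. Hence closures, interiors and distances from closed sets are definable, uniformly in definable families.

\begin{lem}\label{lem:induction}
For each $n$ let $\mathcal C_n$ be a boolean algebra of definable subsets of $M^n$ that contains the closed definable sets. Suppose that $\pi(A)\in\mathcal C_n$ whenever $A\in\mathcal C_{n+1}$. Then every definable subset of $M^n$ is in $\mathcal C_n$.
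\end{lem}
\begin{proof}
By \cite{DM}, finitely many iterations of $A\mapsto\cl(A)\setminus A$ take any constructible set to $\emptyset$. Since $A=\cl(A)\setminus(\cl(A)\setminus A)$, a definable constructible set is a boolean combination of closed definable sets. This covers quantifier-free formulas. Now use prenex normal form.
\end{proof}

\subsection*{Descriptive set theory}
Our reference is Kechris \cite{Kechris}. Besides the basic theory of Borel and projective sets and of Baire category, we need number uniformization.

\begin{fact}[{\cite[35.1]{Kechris}}]\label{fact:unif}
Let $X$ be Polish and let $R\subseteq X\times\N$ be $\bP^1_1$. Then there is a $\bP^1_1$ set $R^*\subseteq R$ such that $R^*_x$ is a singleton whenever $R_x\neq\emptyset$.
\end{fact}

The following consequence is classical. We include the proof.

\begin{lem}\label{lem:sections}
Let $X$ be Polish, $Y$ compact metrizable and $A\subseteq X\times Y$ Borel. Then $\{x : A_x \text{ is closed and non-empty}\}$ is $\bP^1_1$.
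\end{lem}
\begin{proof}
Let $(V_j)_{j\in\N}$ be a basis of $Y$. The set
\[
R:=\{(x,y,j): y\in V_j,\ A_x\cap V_j=\emptyset\}
\]
is $\bP^1_1$. Let $R^*$ uniformize it in $j$. The section $A_x$ is closed if and only if for every $y\notin A_x$ there is $j$ with $(x,y,j)\in R$. This is a $\bP^1_1$ condition on $x$. The set
\[
J:=\{(x,j): \exists y\notin A_x\ \forall i\neq j\ (x,y,i)\notin R^*\}
\]
is $\bS^1_1$. Suppose that $A_x$ is closed. Then $j\in J_x$ if and only if $(x,y,j)\in R^*$ for some $y$, so $\bigcup_{j\in J_x}V_j=Y\setminus A_x$. Hence $A_x$ is empty if and only if finitely many $V_j$ with $j\in J_x$ cover $Y$. This is a $\bS^1_1$ condition on $x$.
\end{proof}

\subsection*{Automata}
For infinite $P\subseteq\N$ let $\B_P:=(P,\Pow(P),\in,s_P)$, where $s_P$ is the successor function of $P$. This structure is isomorphic to $\B$. We regard an element of $\Pow(P)^k$ as an infinite word over $\{0,1\}^k$ whose positions are the elements of $P$.

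\begin{fact}[B\"uchi \cite{Buchi}, McNaughton \cite{McN}]\label{fact:mcn}
Let $L\subseteq\Pow(P)^k$ be definable without parameters in $\B_P$. Then there are a deterministic finite automaton and a collection $\mathcal W$ of sets of its states such that $\alpha\in L$ if and only if $\Inf(\alpha)\in\mathcal W$. Here $\Inf(\alpha)$ is the set of states that occur infinitely often in the run on $\alpha$.
\end{fact}

We also use automata whose transitions depend on the position. Fix $\ell,N\geq1$. An \textbf{$N$-state advice over $P$} is a family $\alpha=(f_p,G_p)_{p\in P}$ with
\[
f_p:\{0,\dots,N-1\}\times\{0,1\}^\ell\to\{0,\dots,N-1\},\qquad G_p\subseteq\{0,\dots,N-1\}.
\]
It reads a non-empty $s\in\Fin^\ell$ with $s\subseteq P$ as follows. Starting in state $0$, it visits the elements $p\leq\max s$ of $P$ in increasing order. At $p$ it moves from state $r$ to $f_p(r,s(p))$, where $s(p)\in\{0,1\}^\ell$ records which coordinates of $s$ contain $p$. It accepts $s$ if the final state lies in $G_{\max s}$. Let $L(\alpha)$ be the set of accepted tuples.

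Fix a surjection from some $\{0,1\}^k$ onto the finite set of possible pairs $(f_p,G_p)$, and use it to regard the elements of $\Pow(P)^k$ as advices. Then the relation $s\in L(\alpha)$ is definable without parameters in $\B_P$, and for fixed $s$ it is a clopen condition on $\alpha$.

\section{Structures without dense chains}\label{sec:chains}

\begin{defn}
A \textbf{dense chain} consists of a non-empty closed definable set $Y\subseteq M^n$ and a definable chain $\mathcal F$ of closed subsets of $Y$, each nowhere dense in $Y$, whose union is dense in $Y$.
\end{defn}

The next proof exhausts a definable set by compact sets, a method that goes back to Miller and Speissegger \cite{MS} and is also used in \cite{AG}.

\begin{prop}\label{prop:noiseless}
If there is no dense chain, then $\M$ is strongly noiseless.
\end{prop}
\begin{proof}
We first observe that for every closed definable set $Y$:
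\begin{itemize}
\item[$(*)$] the union of a definable chain of nowhere dense subsets of $Y$ is nowhere dense in $Y$.
\end{itemize}
Otherwise the closure of the union has non-empty interior $U$ in $Y$, and the sets $\cl(F)\cap\cl(U)$, for $F$ in the chain, form a dense chain in $\cl(U)$.

Let $\mathcal C_n$ consist of the definable $A\subseteq M^n$ such that, for every closed definable $Y$, the boundary of $A\cap Y$ in $Y$ is nowhere dense in $Y$. This is a boolean algebra containing the closed definable sets. If such a boundary has non-empty interior $U$ in $Y$, then $A$ is dense and codense in $\cl(U)$. So a definable set is in $\mathcal C_n$ if and only if it is not dense and codense in any non-empty closed definable set.

Let $A\in\mathcal C_{n+1}$, and suppose that $\pi(A)$ is dense and codense in a non-empty closed definable set $Y$. Replace $A$ by $A\cap(Y\times M)$. The boundary $W$ of $A$ in $\cl(A)$ is nowhere dense in $\cl(A)$, so $\cl(A)\setminus W$ is a dense subset of $A$. It is the union of the compact sets
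\[
A_{r,\varepsilon}:=\{z\in\cl(A): d(z,(o,\dots,o))\leq r,\ d(z,W)\geq\varepsilon\}\qquad(r,\varepsilon\in\Gamma_{>0}).
\]
Each $\pi(A_{r,\varepsilon})$ is a closed subset of $\pi(A)$ and is therefore nowhere dense in $Y$. Apply $(*)$ first to the union over $\varepsilon$ and then to the union over $r$. It follows that $\pi(\cl(A)\setminus W)$ is nowhere dense in $Y$. But this set is dense in $\pi(A)$, a contradiction.

Thus $\pi(A)\in\mathcal C_n$, and by Lemma \ref{lem:induction} every definable subset of $M^n$ lies in $\mathcal C_n$. Finally, if a definable set $A$ were dense and codense in an arbitrary non-empty definable set $Y$, then $A\cap Y$ would be dense and codense in $\cl(Y)$.
\end{proof}

\begin{prop}\label{prop:borel}
If $\M$ is strongly noiseless, then every definable set is Borel and $\M$ does not interpret $\B$.
\end{prop}
\begin{proof}
Let $(B_i)_{i\in\N}$ be a family of compact balls that contains a neighborhood basis of every point of $M$. Let $A\subseteq M^{n+1}$ be definable and Borel. A non-empty section $A_x$ has interior in $\cl(A_x)$. Therefore
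\[
\pi(A)=\bigcup_i\{x: A_x\cap B_i\text{ is closed and non-empty}\}.
\]
By Lemma \ref{lem:sections} the analytic set $\pi(A)$ is also coanalytic, so it is Borel by Suslin's theorem. Lemma \ref{lem:induction} gives the first assertion.

Suppose that $\M$ interprets $\B$. Let $\tau:D\to\Pow(\N)$ be the coordinate map of the second sort, where $D\subseteq M^k$ is definable. Each set $\{z\in D: i\in\tau(z)\}$ is definable, so $\tau$ is Borel. For $S\subseteq\N$ the non-empty set
\[
D_S:=\{z\in D:\tau(z)\triangle S\text{ is finite}\}
\]
is definable. For open $V\subseteq M^k$, the set $\{S: D_S\cap V\neq\emptyset\}$ is analytic and invariant under finite changes. By the topological zero-one law it is meager or comeager. Letting $V$ range over a countable basis, we see that $\cl(D_S)$ is the same set $Y$ for comeager many $S$. Choose two such sets $S,S'$ with $S\triangle S'$ infinite. Then $D_S$ and $D_{S'}$ are disjoint and both dense in $Y$, a contradiction.
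\end{proof}

\section{Construction of a scale}\label{sec:scale}

\begin{defn}
A \textbf{scale} consists of a definable set $\{q_0>q_1>\cdots\}\subseteq\Gamma$ with $q_n\to0$, a compact definable set $Z\subseteq M^k$, and a continuous surjection $\sigma:Z\to\Pow(\N)$ such that $\{(z,q_n):n\in\sigma(z)\}$ is definable.
\end{defn}

Given a scale, we identify $n$ with $q_n$ and $\Pow(\N)$ with a quotient of $Z$. This interprets $\B$ in $\M$. In particular, we may quantify over subsets of $\N$ and use any of them as a parameter. For every infinite $P\subseteq\N$, keeping only the $q_n$ with $n\in P$ and renumbering gives a new scale, the \textbf{restriction} to $P$.

On the real line, Hieronymi and Walsberg \cite{HW18} obtain $\B$ by coding a sufficiently sparse sequence into one parameter. We follow the same plan, but have no order on $M$. Instead we control two parameters in alternation, an idea related to the oscillation coding of Veli\v{c}kovi\'c and Woodin \cite{VW}.

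\begin{prop}\label{prop:scale}
If there is a dense chain, then there is a scale.
\end{prop}
\begin{proof}
Let $\mathcal F$ be a dense chain in $Y\subseteq M^n$, and put $\Delta:=\{d(o,y):y\neq o\}$. This definable set has infimum $0$, and it is closed in $(0,\infty)$ because $M$ is proper. For $\gamma\in\Delta$ consider the open set
\[
O_\gamma:=\{(x,y)\in M^n\times M^n: d(x,F)<\gamma<d(y,F)\text{ for some }F\in\mathcal F\}.
\]
Since $\mathcal F$ is a chain, $(x,y)$ and $(y,x)$ cannot both lie in $O_\gamma$. For $z\in M^{2n}$ let $\Omega(z):=\{\gamma\in\Delta:z\in O_\gamma\}$.

\medskip\noindent\emph{Claim.} For every non-empty relatively open $V\subseteq Y^2$ there is $\theta(V)>0$ with the following property. Let $0<\delta'<\delta<\theta(V)$ and $J=[\delta',\delta]\cap\Delta$. Then there are non-empty relatively open sets $V^+,V^-\subseteq Y^2$, with compact closures contained in $V$, such that
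\[
J\subseteq\Omega(z)\ \text{ for } z\in\cl(V^+),\qquad J\cap\Omega(z)=\emptyset\ \text{ for } z\in\cl(V^-).
\]

Indeed, take non-empty relatively open $V_1,V_2\subseteq Y$ with $V_1\times V_2\subseteq V$. Some $F\in\mathcal F$ meets both. For $i=1,2$ choose $x_i\in V_i\cap F$ and $y_i\in V_i\setminus F$, and put $\theta(V):=\min_i d(y_i,F)$. Sufficiently small neighborhoods $V^+$ of $(x_1,y_2)$ and $V^-$ of $(y_1,x_2)$ are as required. This proves the Claim.

\medskip
We recursively choose $\delta_i\in\Delta$ and finite families $\mathcal V_i$ of relatively open sets, starting with $\mathcal V_0=\mathcal V_1=\{Y^2\}$. Take $\delta_i$ smaller than $\theta(V)$ for all $V\in\mathcal V_i$, and smaller than $\delta_{i-1}/2$ if $i>0$. Once $\delta_{i+1}$ is chosen, put $J_i:=[\delta_{i+1},\delta_i]\cap\Delta$. Let $\mathcal V_{i+2}$ consist of the sets $V^+$ and $V^-$ given by the Claim for $V\in\mathcal V_i$ and $J=J_i$. For $e\in\{0,1\}$ define the compact set
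\[
Z_e:=\bigcap_{j\geq1}\ \bigcup_{V\in\mathcal V_{2j+e}}\cl(V).
\]
For each $i$ of parity $e$, the set $Z_e$ splits into two compact parts. On one of them $J_i\subseteq\Omega(z)$, and on the other $J_i\cap\Omega(z)=\emptyset$. By compactness, any simultaneous choice between these alternatives for all $i$ of parity $e$ is realized by a point of $Z_e$.

Choose $z_0\in Z_0$ and $z_1\in Z_1$ such that $\Omega(z_e)$ contains $J_{4j+e}$ and is disjoint from $J_{4j+2+e}$ for all $j$. Put
\[
A:=\Omega(z_0)\cap\Omega(z_1),\qquad B:=(\Delta\cap(0,\delta_0])\setminus(\Omega(z_0)\cup\Omega(z_1)).
\]
For every $j$, the set $A$ contains $\delta_{4j+1}$ and misses $[\delta_{4j+4},\delta_{4j+2}]$, while $B$ contains $\delta_{4j+3}$ and misses $[\delta_{4j+2},\delta_{4j}]$. So every $\gamma\in B$ lies in some interval $(\delta_{4j+4},\delta_{4j+2})$, and then
\[
\sup(A\cap(0,\gamma))=\sup(A\cap(0,\delta_{4j+4}))=:q_j\in J_{4j+4}.
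\]
These suprema are least upper bounds in $\Delta$. Hence $Q:=\{q_j:j\in\N\}$ is definable. Since the indices $4j+4$ are even, every subset of $Q$ has the form $Q\cap\Omega(z)$ with $z\in Z_0$. In particular, every subsequence of $(q_j)$ is definable.

It remains to arrange continuity. Let $H_j$ be the complement of $O_{q_j}$. The set $Z_0\setminus H_j$ is compact, so it has positive distance from $H_j$. After passing to a subsequence, this distance is at least $q_{j+1}$ for every $j$. Fix a definable compact ball containing $Z_0$. Let $Z$ be the set of all $z$ in this ball such that, for every $j$, either $z\in H_j$ or $d(z,H_j)\geq q_{j+1}$. Then $Z$ is compact and definable, and it contains $Z_0$. The map $\sigma(z):=\{j:z\notin H_j\}$ is continuous on $Z$ and maps $Z$ onto $\Pow(\N)$.
\end{proof}

\section{Arithmetic or finite memory}\label{sec:memory}

Fix a scale. We give $\Pow(\N)$ the metric $d(S,T):=q_{\min(S\triangle T)}$ for $S\neq T$. A \textbf{space} is a finite product of copies of $M$ and $\Pow(\N)$. Every space is proper, and its metric is a definable map into $\Gamma$.

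\subsection*{Defining arithmetic}
The next lemma is in the spirit of Elgot and Rabin \cite{ER}.

\begin{lem}\label{lem:arith}
Let $\mathcal E$ be a definable family of equivalence relations on $\N$. Suppose that for every $k$, each equivalence relation with at most $k$ classes on a finite subset of $[k,\infty)$ is the restriction of a member of $\mathcal E$. Then $\M$ interprets $\ZZ$.
\end{lem}
\begin{proof}
For $a,b\in\Fin$ write $a\approx b$ if, for some $E\in\mathcal E$, the set $E\cap(a\times b)$ is the graph of a bijection from $a$ to $b$. This relation is definable and symmetric, and it implies $|a|=|b|$. Conversely,
\begin{equation}\label{eq:far}
\text{if }|a|=|b|\leq k\text{ and }a\cup b\subseteq[k,\infty),\text{ then }a\approx b.
\end{equation}
To see this, take a bijection $f:a\to b$ that fixes $a\cap b$ pointwise, and apply the hypothesis to the partition of $a\cup b$ into the sets $\{i,f(i)\}$ with $i\in a$.

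Call $a$ \textbf{mobile} if for every $m$ there is $b\subseteq[m,\infty)$ with $a\approx b$. Subsets of mobile sets are mobile, and by \eqref{eq:far} there are mobile sets of every finite cardinality. Again by \eqref{eq:far}, two mobile sets $a,a'$ have the same cardinality if and only if $a\approx b\approx b'\approx a'$ for some $b,b'$.

Let $m_j$ be the least $m$ such that $[0,m)$ contains a mobile set of cardinality $j$. Deleting the largest element of a mobile set shows that $m_j<m_{j+1}$. The map $\mu(a):=m_{|a|}$ on mobile sets is definable. We have $i+j=k$ if and only if there are disjoint $a,b$ such that $a\cup b$ is mobile and
\[
(\mu(a),\mu(b),\mu(a\cup b))=(m_i,m_j,m_k).
\]
Using $\{m_j:j\in\N\}$ and its subsets, we have interpreted $(\N,\Pow(\N),\in,+)$.

In this structure multiplication is definable by a classical argument. The number $i$ divides $j$ if and only if $j$ lies in every set that contains $0$ and is closed under adding $i$. The least common multiple of $i$ and $i+1$ is $i^2+i$, and $(i+j)^2=i^2+2ij+j^2$.
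\end{proof}

\subsection*{A uniform bound}
In the next proposition it is essential that neither $N$ nor $m$ depends on $x$.

\begin{prop}\label{prop:key}
Suppose that $\M$ does not interpret $\ZZ$. Let $X$ be a space and let $R\subseteq X\times\Fin^\ell$ be definable. Then there is $N$ with the following property. For every $n$ there is $m>n$ such that, for each $x\in X$, there are at most $N$ distinct sets of the form
\[
\{t\in\Fin^\ell: t\subseteq[m,\infty),\ s\cup t\in R_x\}\qquad\text{with } s\subseteq[0,n).
\]
\end{prop}
\begin{proof}
For $x\in X$, $n\in\N$, $t\in\Fin^\ell$ and $I\in\Fin$ put
\[
c(x,n,t):=\{s\subseteq[0,n):s\cup t\in R_x\},\qquad C(x,n,I):=\{c(x,n,t):t\subseteq I\}.
\]
Suppose that the proposition fails. For each $k$ let $n_k$ witness the failure for $N=2^k$. A matrix of zeros and ones with more than $2^k$ distinct rows has more than $k$ distinct columns. So for every $m$ there are $x\in X$ and a finite $I\subseteq[m,\infty)$ with $|C(x,n_k,I)|>k$. For fixed $k$ there are only finitely many possible values of $C(x,n_k,I)$. Hence there is a single set $C_k$ with $|C_k|>k$ such that for every $m$
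\[
C_k=C(x,n_k,I)\quad\text{for some }x\in X\text{ and some finite }I\subseteq[m,\infty).
\]
We can therefore partition $\N$ into consecutive non-empty finite intervals $I_0,I_1,\dots$ such that
\begin{equation}\label{eq:blocks}
\text{for all }k\leq j\text{ there is }x\in X\text{ with }C_k\subseteq C(x,n_k,I_j).
\end{equation}
We use the set of left endpoints as a parameter, and represent the index $j$ by $\min I_j$.

The witnesses $x$ in \eqref{eq:blocks} depend on $j$, and there may be no definable way to choose them. However, only a finite part of $R_x$ matters for each interval, and this part can be chosen definably. To do so, order the finite subsets of any linear order by declaring $H<H'$ when the least element of $H\triangle H'$ lies in $H'$. This gives a definable linear order on $\Fin$, hence on $\Fin^\ell$, and hence on every definable family of finite subsets of $\Fin^\ell$.

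Let $p=(x',n,I')\in X\times\N\times\Fin$. Call $x$ \textbf{admissible} for $(p,j)$ if $C(x',n,I')\subseteq C(x,n,I_j)$, that is, if
\[
\forall t'\subseteq I'\ \exists t\subseteq I_j\ \forall s\subseteq[0,n)\quad(s\cup t'\in R_{x'}\leftrightarrow s\cup t\in R_x).
\]
Let $H_{p,j}$ be the least of the finitely many sets $\{u\in R_x:u\subseteq[0,n)\cup I_j\}$ with $x$ admissible for $(p,j)$. If no $x$ is admissible, put $H_{p,j}:=\emptyset$. The family $(H_{p,j})$ is definable. For $T\in\Pow(\N)^\ell$ put
\[
\chi_{p,T}(j):=\{s\subseteq[0,n):s\cup(T\cap I_j)\in H_{p,j}\},
\]
and let $E_{p,T}$ be the equivalence relation $\chi_{p,T}(j)=\chi_{p,T}(j')$. These relations form a definable family $\mathcal E$.

Given $k$, choose $p=(x',n_k,I')$ with $C(x',n_k,I')=C_k$. Let $j\geq k$. By \eqref{eq:blocks}, the set $H_{p,j}$ comes from an admissible $x$, and for this $x$ we have $\chi_{p,T}(j)=c(x,n_k,T\cap I_j)$. So we can give $\chi_{p,T}(j)$ any value in $C_k$ by choosing $T\cap I_j$. The choices for different $j$ are independent. Thus every equivalence relation with at most $k$ classes on a subset of $[k,\infty)$ is the restriction of some $E_{p,T}$. Apply Lemma \ref{lem:arith} to the restriction of the scale to the left endpoints. It shows that $\M$ interprets $\ZZ$, a contradiction.
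\end{proof}

The passage from this bound to automata is the Myhill--Nerode argument for automata with advice; see \cite{KRSZ}.

\begin{cor}\label{cor:advice}
Suppose that $\M$ does not interpret $\ZZ$. For each $j\in\N$ let $X_j$ be a space and let $R^j\subseteq X_j\times\Fin^{\ell_j}$ be definable. Then there are an infinite $P\subseteq\N$ and numbers $N_j$ such that, for all $j$ and all $x\in X_j$, some $N_j$-state advice $\alpha$ over $P$ satisfies
\[
L(\alpha)=\{s\in R^j_x: s\text{ is non-empty and }s\subseteq P\}.
\]
\end{cor}
\begin{proof}
Choose $P=\{p_0<p_1<\cdots\}$ such that, for all $j<i$, the number $p_i$ is at least the $m$ given by Proposition \ref{prop:key} for $R^j$ and $n=p_{i-1}+1$. Fix $j$ and $x$. For $s\subseteq\{p_0,\dots,p_{i-1}\}$, call
\[
\{t\in\Fin^{\ell_j}: t\subseteq\{p_i,p_{i+1},\dots\},\ s\cup t\in R^j_x\}
\]
the $i$-th residual of $s$. For $i>j$ the number of $i$-th residuals is at most the $N$ of Proposition \ref{prop:key}. For $i\leq j$ it is at most $2^{j\ell_j}$. So it is bounded by a number $N_j$ independent of $i$ and $x$.

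For each $i$, number the $i$-th residuals starting from $0$ and use these numbers as states. For $s\subseteq\{p_0,\dots,p_i\}$, the $(i+1)$-st residual of $s$ is determined by $s(p_i)$ and the $i$-th residual of $s\cap[0,p_i)$. This defines $f_{p_i}$. Let $G_{p_i}$ consist of the $(i+1)$-st residuals that contain the empty tuple.
\end{proof}

\section{Quantifier elimination}\label{sec:qe}

Throughout this section we fix a scale and assume that $\M$ does not interpret $\ZZ$. A subset of a space is $\boldsymbol{\DS}$ if it is the union of a definable family $(F_n)_{n\in\N}$ of closed sets. Such a family can be taken to be increasing. Closed definable sets are $\DS$, and so are finite unions and finite intersections of $\DS$ sets. Over the real field these sets are projections of closed definable sets, so they are $\DS$ in the sense of \cite{MS}.

For an infinite set $T=\{t_0<t_1<\cdots\}\subseteq\N$ we write $T|i:=\{t_0,\dots,t_i\}$.

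\subsection*{Projections}

\begin{lem}\label{lem:scheme}
Let $X,X'$ be spaces and let $A\subseteq X\times X'$ be a difference of two $\DS$ sets. Then there is a definable family $(K_s)$ of closed subsets of $X\times X'$, indexed by the non-empty $s\in\Fin$, such that the sets $K_T:=\bigcap_i K_{T|i}$ have the following properties.
\begin{itemize}
\item[(i)] For every infinite $P\subseteq\N$, the set $A$ is the union of the $K_T$ with $T\subseteq P$ infinite.
\item[(ii)] If $T$ is infinite and $d(x,\cl(\pi(K_{T|i})))\leq q_{t_i}$ for all $i$, then $x\in\pi(K_T)$.
\end{itemize}
\end{lem}
\begin{proof}
Write $A=\bigcup_nF_n\setminus\bigcup_nH_n$ with increasing definable families of closed sets, and fix a point $z_*\in X\times X'$. Suppose that there is an unbounded definable function $\rho:\N\to\Gamma$. Then we may take $\rho$ to be non-decreasing, and intersect $F_n$ with the closed ball of radius $\rho(n)$ around $z_*$. So we may assume that
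\begin{equation}\label{eq:bounded}
\text{all }F_n\text{ are compact, or all definable functions }\N\to\Gamma\text{ are bounded.}
\end{equation}
For $s=\{s_0<\dots<s_k\}$ put
\[
K_s:=\{z\in F_{s_0}: d(z,H_{s_i})\geq q_{s_{i+1}}\text{ for all }i<k\}.
\]
Clearly $K_T\subseteq A$. Given $z\in A$, choose $t_0\in P$ with $z\in F_{t_0}$, and then choose $t_{i+1}\in P$ above $t_i$ with $q_{t_{i+1}}\leq d(z,H_{t_i})$. Then $z\in K_T$. This proves (i).

Under the hypothesis of (ii), the closed sets
\[
E_i:=\{(x',y)\in K_{T|(i+1)}: d(x,x')\leq q_{t_i}\}
\]
are non-empty, because $q_{t_{i+1}}<q_{t_i}$. They decrease with $i$ and are contained in $F_{t_0}$. The function $t_i\mapsto d(z_*,E_i)$ on $T$ is definable, using $x$ and $T$ as parameters. By either alternative in \eqref{eq:bounded} it is bounded. Since the space is proper, the $E_i$ have a common point. This point lies in $K_T$ and has first coordinate $x$.
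\end{proof}

\begin{prop}\label{prop:projection}
Let $X,X'$ be spaces. If $A\subseteq X\times X'$ is a boolean combination of $\DS$ sets, then so is $\pi(A)$.
\end{prop}
\begin{proof}
The set $A$ is a finite union of differences of $\DS$ sets, so we may assume that it is one such difference. Take $(K_s)$ from Lemma \ref{lem:scheme} and put $h_s(x):=d(x,\cl(\pi(K_s)))$. Each $h_s$ is continuous or identically $+\infty$. Apply Corollary \ref{cor:advice} to the definable set
\[
R:=\{(x,s)\in X\times\Fin: s\neq\emptyset,\ h_s(x)<q_{\max s}\}.
\]
We obtain an infinite set $P$ and a number $N$. Code the $N$-state advices over $P$ by the elements of $\Pow(P)^k$. Let $C$ be the set of all $(x,\alpha)\in X\times\Pow(P)^k$ such that for every non-empty finite $s\subseteq P$
\[
\big(h_s(x)<q_{\max s}\ \Rightarrow\ s\in L(\alpha)\big)\quad\text{and}\quad\big(s\in L(\alpha)\ \Rightarrow\ h_s(x)\leq q_{\max s}\big).
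\]
This set is definable. It is closed, because $s\in L(\alpha)$ is a clopen condition on $\alpha$. By the choice of $P$ and $N$, every section $C_x$ is non-empty.

Let $L$ be the set of all $\alpha\in\Pow(P)^k$ for which there is an infinite $T\subseteq P$ such that $T|i\in L(\alpha)$ for all $i$. This set is definable without parameters in $\B_P$. We claim that
\begin{equation}\label{eq:reduction}
x\in\pi(A)\iff\alpha\in L\qquad\text{for all }(x,\alpha)\in C.
\end{equation}
If $x\in\pi(A)$, then Lemma \ref{lem:scheme}(i) gives an infinite $T\subseteq P$ with $h_{T|i}(x)=0$ for all $i$. So $T$ witnesses that $\alpha\in L$. Conversely, if $T$ witnesses that $\alpha\in L$, then $h_{T|i}(x)\leq q_{t_i}$ for all $i$. Lemma \ref{lem:scheme}(ii) gives $x\in\pi(K_T)\subseteq\pi(A)$.

Take an automaton and a collection $\mathcal W$ for $L$ as in Fact \ref{fact:mcn}. For a set $W$ of states, let $U_{W,n}$ be the set of all $\alpha$ whose run is in $W$ after every position $p\in P$ with $p\geq n$. These sets are closed and uniformly definable. As $\Pow(P)^k$ is compact, each $\pi(C\cap(X\times U_{W,n}))$ is closed. Hence
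\[
D_W:=\bigcup_n\pi\big(C\cap(X\times U_{W,n})\big)=\{x:\Inf(\alpha)\subseteq W\text{ for some }\alpha\in C_x\}
\]
is $\DS$. Let $x\in X$. Since $C_x\neq\emptyset$, there is $W$ with $x\in D_W$. If $W$ is minimal with this property, then $\Inf(\alpha)=W$ for some $\alpha\in C_x$. In that case, by \eqref{eq:reduction}, $x\in\pi(A)$ if and only if $W\in\mathcal W$. Therefore
\[
\pi(A)=\bigcup_{W\in\mathcal W}\Big(D_W\setminus\bigcup_{W'\subsetneq W}D_{W'}\Big).\qedhere
\]
\end{proof}

The last step of this proof is a simple definable instance of the fact that Borel classes descend along maps with compact fibers; compare Saint Raymond \cite{SR}.

\begin{thm}\label{thm:qe}
Every definable subset of $M^n$ or of $\Pow(\N)^n$ is a boolean combination of $\DS$ sets.
\end{thm}
\begin{proof}
For $M^n$, combine Lemma \ref{lem:induction} with Proposition \ref{prop:projection}. Now let $A\subseteq\Pow(\N)^n$ be definable, and apply $\sigma$ coordinatewise on $Z^n$. By the first case, $\sigma^{-1}(A)$ is a boolean combination of $\DS$ sets. The graph of $\sigma$ is closed, and $A$ is the projection of $\{(S,z):z\in\sigma^{-1}(A),\ S=\sigma(z)\}$. So Proposition \ref{prop:projection} applies again.
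\end{proof}

\subsection*{The induced structure}

\begin{prop}\label{prop:pure}
Suppose that the language is countable. Then there is an infinite $P\subseteq\N$ such that, for every $k$, each definable subset of $\Pow(P)^k$ is definable in $\B_P$.
\end{prop}
\begin{proof}
There are countably many definable families such that every definable subset of every $\Fin^\ell$ belongs to one of them. Apply Corollary \ref{cor:advice} to these families to obtain $P$. Every definable set of non-empty tuples of finite subsets of $P$ then has the form $L(\alpha)$. So it is definable in $\B_P$ from the parameter $\alpha$.

By Theorem \ref{thm:qe} it suffices to treat a set $A=\bigcup_{n\in P}F_n$, where $(F_n)$ is a definable family of closed subsets of $\Pow(P)^k$. By the previous paragraph,
\[
E:=\{(\{n\},\{m\},S\cap[0,m)): n,m\in P,\ S\in F_n\}
\]
is definable in $\B_P$. Because the $F_n$ are closed, $S\in A$ if and only if there is $n\in P$ such that $(\{n\},\{m\},S\cap[0,m))\in E$ for all $m\in P$.
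\end{proof}

\section{The trichotomy}

\begin{proof}[Proof of Theorem A]
The three cases exclude each other, because $\ZZ$ interprets $\B$. If there is no dense chain, then (I) holds by Propositions \ref{prop:noiseless} and \ref{prop:borel}. Otherwise Proposition \ref{prop:scale} gives a scale, and so $\M$ interprets $\B$.

Suppose in addition that $\M$ does not interpret $\ZZ$. By Theorem \ref{thm:qe}, every definable set is a boolean combination of $F_\sigma$ sets. The definable set $\{z\in Z:\sigma(z)\text{ is infinite}\}$ is not $F_\sigma$, because $Z$ is compact and the set of infinite subsets of $\N$ is not $\sigma$-compact. Thus (II) holds.

Finally suppose that $\M$ interprets $\ZZ$, and let $\tau:D\to\Pow(\N)$ be the coordinate map of the second sort. Assume for a contradiction that, for some $N\geq1$, every definable $\bS^1_N$ set is $\bP^1_N$. Then the definable $\bS^1_N$ sets are closed under complements, so by Lemma \ref{lem:induction} every definable set is $\bS^1_N$. In particular, the sets $\{z\in D:i\in\tau(z)\}$ and $\{z\in D:i\notin\tau(z)\}$ are $\bS^1_N$, and hence so is the graph of $\tau$. Every projective $L\subseteq\Pow(\N)$ is definable in $\ZZ$, so $\tau^{-1}(L)$ is definable in $\M$. It follows that $L=\tau(\tau^{-1}(L))$ is $\bS^1_N$. This is impossible, because the projective hierarchy does not collapse. Thus (III) holds.
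\end{proof}

By Propositions \ref{prop:noiseless}, \ref{prop:borel} and \ref{prop:scale}, there is a scale whenever $\M$ interprets $\B$.

\begin{proof}[Proof of Theorem C]
Take a scale. If the language is countable, replace it by its restriction to the set $P$ of Proposition \ref{prop:pure}. Then (2) holds, since elements of $P$ can be coded by singletons. Part (1) is Theorem \ref{thm:qe}, which holds for every scale.
\end{proof}

\subsection*{Expansions of the real line}

\begin{proof}[Proof of Theorem B]
(1) The endpoints of the complementary intervals of a Cantor set form a dense and codense subset of it. So if $\mathcal R$ defines a Cantor set, then it is not strongly noiseless, and it interprets $\B$.

Conversely, suppose that $\mathcal R$ interprets $\B$, and take a scale with $Z\subseteq\R^k$. Let $g(S)$ be the lexicographically least point of $\sigma^{-1}(S)$. Then $g:\Pow(\N)\to\R^k$ is a definable injection. The points of $Z$ that are not least in their fiber form a $\sigma$-compact set, so $g$ has Borel graph. Hence there are dense open sets $G_i\subseteq\Pow(\N)$ such that the restriction of $g$ to $G:=\bigcap_iG_i$ is continuous.

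For a finite binary word $u$, let $[u]$ be the cylinder of all sets whose characteristic sequence begins with $u$. There are a coordinate $f$ of $g$ and a word $u_0$ such that $f$ is not constant on $G\cap[u]$ for any $u$ extending $u_0$. Otherwise we could make the coordinates constant one after another, contradicting the injectivity of $g$.

Put $U_0:=\{u_0\}$ and
\[
U_{i+1}:=\{uvw_i:u\in U_i,\ v\in\{0,1\}^{l_i}\},
\]
where $l_i\geq1$ and the word $w_i$ are chosen as follows. By continuity on $G$, we can take $l_i$ so large that for each $u\in U_i$ two of the sets $f(G\cap[uv])$ are disjoint. Then we build $w_i$ by finitely many extensions, one for each word $uv$, so that $[uvw_i]\subseteq G_i$ and $f(G\cap[uvw_i])$ has diameter less than $2^{-i-l_i}/|U_i|$.

The compact set $E:=\bigcap_i\bigcup_{u\in U_i}[u]$ is contained in $G$. It has the form $\{S:S\setminus W=S_0\}$ for suitable $W,S_0\subseteq\N$, so it is definable. Its image $f(E)$ is non-empty and compact. This image is Lebesgue null by the choice of the $w_i$, and it has no isolated points by the choice of the $l_i$. So $f(E)$ is a definable Cantor set.

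(2) This follows from (1) and Theorem A.

(3) Let $A\subseteq\R^{n+1}$ be definable. From a non-empty closed subset of $\R$ we can definably select the largest element of least absolute value. So it suffices to define, uniformly in $x\in\pi(A)$, a non-empty closed subset of $A_x$.

Suppose that $\mathcal R$ is in case (I); here compare \cite[Section 6]{HNW}. Put $W_x:=\cl(\cl(A_x)\setminus A_x)$. If $W_x$ is empty, then $A_x$ is closed. Otherwise, strong noiselessness gives $A_x\setminus W_x\neq\emptyset$. Let $r:=1+\inf\{|y|:y\in A_x\setminus W_x\}$, and take the set of points of $\cl(A_x)\cap[-r,r]$ at maximal distance from $W_x$. This distance is positive, so the set is contained in $A_x$.

Suppose that $\mathcal R$ is in case (II). By Theorem \ref{thm:qe} we may assume that $A$ is a difference of two $\DS$ sets. Take $(K_s)$ from Lemma \ref{lem:scheme}. Call $s\in\Fin$ viable for $x$ if it is an initial segment of an infinite $T$ with $x\in\pi(K_T)$. Define $T_x=\{t_0<t_1<\cdots\}$ by taking each $t_i$ least such that $\{t_0,\dots,t_i\}$ is viable for $x$. Since we can quantify over subsets of $\N$, the map $x\mapsto T_x$ is definable. By Lemma \ref{lem:scheme}(ii), the section $(K_{T_x})_x$ is non-empty, and it is a closed subset of $A_x$.
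\end{proof}

\end{document}
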